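\documentclass[reqno]{amsart}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[hidelinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{ques}[thm]{Question}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calI}{\mathcal{I}}

\title{Surfaces with Ample Cotangent Bundle and Prescribed Chern Numbers and Fundamental Group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the geography of complex projective surfaces with ample cotangent bundle. Their Chern numbers satisfy $c_2<c_1^2\le 3c_2$ and Noether's congruence. We prove that every large pair satisfying these conditions is realized, outside two strips of sublinear width along the boundary, and that the fundamental group can be prescribed to be any projective group. As an application, the Chern slopes of simply connected surfaces with ample cotangent bundle are exactly the rational numbers in $(1,3)$. This answers questions of Debarre and of Conduch\'e and Palmieri, and it implies two conjectures of Troncoso and Urz\'ua.
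\end{abstract}

\maketitle

\section{Introduction}\label{section: introduction}

The geography problem asks which pairs of integers occur as the Chern numbers $(c_1^2,c_2)$ of a minimal complex surface of general type. For example, Sommese \cite{Som} showed that every rational number in $[1/5,3]$ is the \textbf{Chern slope} $c_1^2/c_2$ of such a surface. The problem is harder when the fundamental group is fixed. Persson \cite{Per} realized the rational slopes between $1/5$ and $2$ by simply connected surfaces, and density in $[2,3]$ was proved more than thirty years later by Roulleau and Urz\'ua \cite{RU}.

One can also strengthen the positivity hypothesis and require the cotangent bundle to be ample. Such a surface has ample canonical class and is Kobayashi hyperbolic. Its Chern numbers satisfy
\begin{equation}\label{eqn: necessary}
c_2<c_1^2\le 3c_2,\qquad c_1^2+c_2\equiv 0 \pmod{12}.
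\end{equation}
The surfaces of general type with $c_1^2=3c_2$ are the compact ball quotients, and their cotangent bundles are ample. See \cite[\S3.3]{Deb} for these facts. This leads to the following question.

\begin{ques}\label{ques: main}
Which pairs satisfying \eqref{eqn: necessary} are the Chern numbers of a surface with ample cotangent bundle? Does the answer change when the fundamental group is prescribed?
\end{ques}

Debarre \cite[\S3.3]{Deb} observed that the slope can be arbitrarily close to $1$. He suggested that every rational number in $(1,3]$ should occur. Using complete intersections, Conduch\'e and Palmieri obtained density in the lower half of this interval.

\begin{thm}[\cite{CP}]\label{thm: CP}
The Chern slopes of surfaces with ample cotangent bundle are dense in $[1,2]$.
\end{thm}

They posed density in $[2,3]$ as an open problem. For a prescribed fundamental group, but without any ampleness, Troncoso and Urz\'ua proved the following theorem.

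\begin{thm}[{\cite[Theorem 1.1]{TU}}]\label{thm: TU}
Let $S$ be a smooth projective surface. The Chern slopes of minimal surfaces of general type with fundamental group $\pi_1(S)$ are dense in $[1,3]$.
\end{thm}

They conjectured that the surfaces can be chosen with ample canonical class, and that they can be chosen hyperbolic if $S$ is hyperbolic. The difficulty is that their construction starts from the surfaces of \cite{RU}, which contain many rational curves. Falla Luza \cite{Fal} recently studied the first conjecture, leaving the interval $[2,3]$ open. For recent results on slopes under weaker positivity conditions, see Broder--Gaussier \cite{BG} and L\"u--Xu \cite{LX}.

In this paper, we answer Question \ref{ques: main} for all large pairs outside two strips of sublinear width.

\begin{thm}\label{main: geography}
Let $S$ be a smooth complex projective surface. There is a constant $y_0$ with the following property. For any integers $x,y$ such that
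\begin{equation*}
y\ge y_0,\qquad y+y^{199/200}\le x\le 3y-y^{199/200},\qquad x+y\equiv 0\pmod{12},
\end{equation*}
there is a smooth projective surface $S'$ such that
\begin{enumerate}
\item the cotangent bundle of $S'$ is ample,
\item $c_1^2(S')=x$, $c_2(S')=y$, and the intersection form of $S'$ is odd, and
\item there is a surjective morphism $S'\to S$ inducing an isomorphism of fundamental groups.
\end{enumerate}
\end{thm}

We have not tried to optimize the exponent. As a first application, we determine all the slopes.

\begin{cor}\label{main: slopes}
Let $S$ be a smooth projective surface. Every rational number in $(1,3)$ is the Chern slope of a surface with ample cotangent bundle and fundamental group $\pi_1(S)$. In particular, the set of Chern slopes of surfaces with ample cotangent bundle is $\QQ\cap(1,3]$, and that of the simply connected ones is $\QQ\cap(1,3)$.
\end{cor}

This confirms Debarre's expectation and solves the problem of Conduch\'e and Palmieri. It also implies both conjectures of Troncoso and Urz\'ua. A second application concerns homeomorphism types.

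\begin{cor}\label{main: homeomorphism}
Let $\epsilon>0$. For all but finitely many pairs of positive integers $(a,b)$ with $a$ odd and $\frac12+\epsilon\le \frac ba\le 2-\epsilon$, the manifold $a\,\PP^2\#\,b\,\overline{\PP^2}$ is homeomorphic to a surface with ample cotangent bundle.
\end{cor}

The main step is to construct simply connected surfaces with ample cotangent bundle and slope close to $3$. As in \cite{RU}, we start from Hirzebruch's arrangements of elliptic curves \cite{Hir}, pushed down to a rational surface. We add an auxiliary curve of much smaller degree, pulled back from a plane cubic with an inscribed decagon. Its components become negative after the multiple points are blown up, and yet their meridians are central. One extra triple point on each elliptic curve then makes the fundamental group of the complement of the branch divisor abelian, so that a smooth abelian cover is simply connected. The remaining pairs are reached by complete intersections in a product, following \cite{Cat} and \cite{TU}, and by imposing singularities, an idea going back to \cite{Per}.

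In \S\ref{section: preliminary}, we recall the tools we need and construct the arrangements. In \S\ref{section: existence}, we study their covers and prove the results above.

\section{Preliminaries: Arrangements of Curves}\label{section: preliminary}

This section collects some facts on ampleness and fundamental groups and describes the two families of curves along which our covers branch. Its main result is Proposition \ref{prop: central}.

All varieties are defined over $\CC$. We often use the same letter for a divisor class and its pullback. If $\nu\colon C\to Y$ is a morphism from a smooth projective curve, then $L\cdot C$ denotes $\deg\nu^*L$.

\subsection{Ampleness and Lefschetz Theorems}\label{subsection: tools}

The role of negative curves in the following criterion is familiar from the work of Sommese \cite{Som} and Spurr \cite{Spu} on branched covers.

\begin{lem}\label{lem: criterion}
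Let $Y$ be a smooth projective surface. Let $R\subset Y$ be a curve whose irreducible components are smooth, of genus at least $2$, and of negative self-intersection. Let $L$ be a divisor on $Y$. Suppose that
\begin{enumerate}
\item $aL-R'$ is ample for some $a>0$ and some effective divisor $R'$ supported on $R$, and
\item there is $\delta>0$ such that $\deg Q\ge\delta L\cdot C$ for every nonconstant morphism $\nu\colon C\to Y$ with $\nu(C)\not\subset R$ and every quotient line bundle $Q$ of $\nu^*\Omega^1_Y$.
\end{enumerate}
Then $\Omega^1_Y$ is ample.
\end{lem}

\begin{proof}
Put $A=aL-R'$. By the Barton--Kleiman criterion \cite[Proposition 6.1.18]{Laz}, a vector bundle is ample if and only if the ratios $\deg Q/(A\cdot C)$ have a positive lower bound, where $Q$ runs over the quotient line bundles of its pullbacks to curves. If $\nu(C)\not\subset R$, then $A\cdot C\le aL\cdot C$, so (2) gives such a bound. For each of the finitely many components $\Gamma$ of $R$, the bundle $\Omega^1_Y|_\Gamma$ is an extension of the ample line bundles $\Omega^1_\Gamma$ and $\calO_\Gamma(-\Gamma)$. Hence it is ample, which gives a bound for the remaining curves.
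\end{proof}

A proper morphism $\psi$ from a variety $M$ is \textbf{semismall} if, for every $i\ge0$, the set of points with $i$-dimensional fiber has dimension at most $\dim M-2i$. For a threefold, this says that $\psi$ is generically finite onto its image and contracts no surface to a point.

\begin{thm}\label{thm: Lefschetz}
Let $\psi\colon M\to\PP^r$ be a morphism from a smooth connected quasi-projective variety, and let $M'$ be the preimage of a general hyperplane.
\begin{enumerate}
\item {\rm(\cite[Theorem 1.1]{FL})} If $\dim\overline{\psi(M)}\ge2$, then $M'$ is connected and $\pi_1(M')\to\pi_1(M)$ is surjective.
\item {\rm(\cite[Part II, Theorem 1.1]{GM}, see also \cite[\S2]{TU})} If $M$ is projective of dimension at least $3$ and $\psi$ is semismall, then $\pi_1(M')\to\pi_1(M)$ is an isomorphism.
\end{enumerate}
\end{thm}

Brotbek and Darondeau \cite{BD} proved that a smooth projective variety contains smooth complete intersections of very ample divisors with ample cotangent bundle, of every dimension up to half its own. Applying this to $S\times\PP^2$ and using Theorem \ref{thm: Lefschetz}(2), we get the following lemma.

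\begin{lem}\label{lem: S0}
For every smooth projective surface $S$, there are a smooth projective surface $S_0$ with ample cotangent bundle and a surjective morphism $S_0\to S$ inducing an isomorphism of fundamental groups.
\end{lem}

\subsection{Elliptic Arrangements}\label{subsection: elliptic}

Let $\zeta=e^{\pi\sqrt{-1}/3}$, $J=\CC/\ZZ[\zeta]$ and $T=J\times J$. Consider the homomorphisms $T\to J$ given by
\begin{equation*}
\lambda_1=z_1,\qquad\lambda_2=z_2,\qquad\lambda_3=z_1-z_2,\qquad\lambda_4=z_1-\zeta z_2.
\end{equation*}
Any two of them define an isomorphism $T\simeq J\times J$. Let $\widehat T$ be the blow-up of $T$ at the origin, with exceptional curve $\widehat E$. Let $\widehat D_a$ be the strict transform of $\ker\lambda_a$, and put $\widehat D=\sum_a\widehat D_a$. By Hirzebruch \cite{Hir} and Holzapfel \cite{Hol}, the pair $(\widehat T,\widehat D)$ is the smooth toroidal compactification of a ball quotient (see also \cite{DS}). We need the following standard consequence.

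\begin{lem}\label{lem: ball}
Let $\mu\colon C\to\widehat T$ be a morphism from a smooth projective curve with $\mu(C)\not\subset\widehat D$. If a line bundle $Q$ on $C$ receives a nonzero map from $\mu^*\Omega^1_{\widehat T}(\log\widehat D)$, then
\begin{equation*}
3\deg Q\ge (K_{\widehat T}+\widehat D)\cdot C\ge\deg(\lambda_a\circ\mu)\qquad(1\le a\le4).
\end{equation*}
\end{lem}

\begin{proof}
We may assume that the map is surjective, so that $Q^{-1}$ is a subbundle of the pullback of the logarithmic tangent bundle. Normalize the complex hyperbolic metric on $\widehat T\setminus\widehat D$ so that the bisectional curvature of unit vectors $v,w$ is $-1-|\langle v,w\rangle|^2$. Its Ricci curvature is then $-3$. Since curvature decreases in subbundles, the induced metric on $Q^{-3}\otimes\mu^*\calO(K_{\widehat T}+\widehat D)$ has nonpositive curvature away from $\mu^{-1}(\widehat D)$.

Let $s$ be a local generator of this line bundle at a point of $\mu^{-1}(\widehat D)$, and let $t$ be a local coordinate. By \cite[Theorem 3.1 and Proposition 3.4]{Mum}, the metric and its inverse have at most logarithmic growth in a frame of the logarithmic tangent bundle. So $\log|s|=O(\log|\log|t||)$, and this subharmonic function extends subharmonically across $t=0$. Hence the line bundle has nonpositive degree, which is the first inequality. The second holds because $K_{\widehat T}=\widehat E$ and $\widehat E+\widehat D_a$ is a fiber of $\lambda_a$.
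\end{proof}

We now recall the quotient construction of \cite[\S3]{RU}. Multiplication by $\zeta^2$ has nine fixed points on $T$. Let $\widetilde T$ be the blow-up of $T$ at these points, and put $Z=\widetilde T/\langle\zeta^2\rangle$. By \cite[Proposition 3.1]{RU}, $Z$ is the blow-up of $\PP^2$ at the twelve triple points of the dual Hesse arrangement. In particular, it is simply connected. Each $\lambda_a$ induces an elliptic fibration
\begin{equation*}
f_a\colon Z\longrightarrow J/\langle\zeta^2\rangle=\PP^1.
\end{equation*}
Let $F_a$ be the class of a fiber and $F=\sum_aF_a$. Then $F_a\cdot F_b=3$ for $a\ne b$, so $F^2=36$. Let $B$ be the reduced union of the singular fibers of the four fibrations. It consists of twelve $(-1)$-curves and nine $(-3)$-curves, and the latter form the branch locus of $\widetilde T\to Z$.

Fix a very ample divisor $H$ on $Z$ such that every $H-F_a$ is very ample. The class $F$ is the pullback of an ample class on $T/\langle\zeta^2\rangle$. So a large multiple of $F$ minus the sum of the $(-3)$-curves is ample. Hence there is a constant $\kappa\ge1$ such that
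\begin{equation}\label{eqn: kappa}
H\cdot C\le\kappa F\cdot C,\qquad B\cdot C\le\kappa H\cdot C
\end{equation}
for every irreducible curve $C\not\subset B$.

We call a pair of integers $(N,n)$ \textbf{admissible} if $N\ge24$, $n>1$ and $n\equiv1\pmod{3N}$. For such a pair, put
\begin{equation*}
k=\frac{n^2-1}{3},\qquad g=7(n-1).
\end{equation*}
Both numbers are divisible by $N$.

The nonzero $n$-torsion points of $J$ form $k$ free orbits under $\zeta^2$. Let $D_a\sim kF_a$ be the union of the corresponding smooth fibers of $f_a$, and put $D=\sum_aD_a$. The curve $D$ avoids the $(-3)$-curves, so it can be studied locally on $T$. Its singular points are the images of the nonzero $n$-torsion points of $T$. Those in the kernel of some $\lambda_a$ give $4k$ ordinary triple points, and the others give $3k^2-2k$ ordinary quadruple points. At each point of $D$, the branches of $D+B$ are pairwise transverse.

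We will prescribe the behavior of sections at many points by means of the following lemma.

\begin{lem}\label{lem: interpolation}
Let $C_1,\dots,C_w\in|H|$ be curves, no three of which have a common point. Let $\Sigma=\bigcup_i\Sigma_i$, where $\Sigma_i\subset C_i$ has at most $w$ points. For any $z\in Z$ and any $l\ge3w$, there is a section of $lH$ that vanishes on $\Sigma\setminus\{z\}$ but not at $z$.
\end{lem}

\begin{proof}
Take the sum of the curves $C_i$ not containing $z$. It contains all but at most $2w$ points of $\Sigma$. For each remaining point other than $z$, add a member of $|H|$ through that point avoiding $z$. Then add further members avoiding $z$ to reach the class $lH$.
\end{proof}

Take $w=2n$ general members of $|H|$. Since $w^2\ge4k$, we can assign each component of $D$ to one of them, with at most $w$ components assigned to each. On each component of $D$, choose one point where it meets the assigned curve. We call these $4k$ points the \textbf{marked points}. They are smooth points of $D+B$. Since $g\ge3w+1$, Lemma \ref{lem: interpolation} gives the following property:
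\begin{equation}\label{eqn: jets}
\begin{gathered}
\text{for any $z\in Z$, every $1$-jet at $z$ is realized by a section of $gH$}\\
\text{that vanishes at all marked points other than $z$.}
\end{gathered}
\end{equation}

\subsection{Inscribed Polygons}\label{subsection: polygons}

The local fundamental group of an ordinary triple point is not abelian. The next lemma shows that it becomes abelian when two of the branches meet again nearby.

\begin{lem}\label{lem: local group}
Let $f$ be a holomorphic function on the unit disc with $|f|<1/2$. Suppose that $f$ has exactly two zeros, $0$ and $\epsilon$, both simple. Then the complement of $\{uv(v-f(u))=0\}$ in the bidisc $\{|u|<1,\ |v|<1\}$ has abelian fundamental group.
\end{lem}

\begin{proof}
The homotopy type does not change if we let $v$ range over $\CC$. After removing the line $u=\epsilon$, the coordinates $(u,v/f(u))$ identify the complement with the product of a twice punctured disc and $\CC\setminus\{0,1\}$. Its fundamental group is the product of the free groups on the meridians $\alpha_0,\alpha_\epsilon$ and $\beta_0,\beta_1$. A meridian of the line $u=\epsilon$ is conjugate to $\alpha_\epsilon(\beta_0\beta_1)^{-1}$. So putting the line back imposes the relation $\alpha_\epsilon=\beta_0\beta_1$. Then $\beta_0\beta_1$ commutes with $\beta_0$, and the generators $\alpha_0,\beta_0,\beta_1$ commute pairwise.
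\end{proof}

Fix a smooth plane cubic $P_0$, with a flex as the origin of its group law. For a tuple $q=(q_1,\dots,q_{10})$ of distinct points of $P_0$, let $P_j$ be the line through $q_j$ and $q_{j+1}$. Here and below, the index $11$ is read as $1$. Put $P=P_0+P_1+\dots+P_{10}$.

For general $q$, the vertices $q_j$ are ordinary triple points of $P$ and all other singular points are nodes. Indeed, the third intersection points $-q_j-q_{j+1}$ are distinct from each other and from the vertices. Moreover, among any three sides there is one with a vertex that does not belong to the other two. Moving this vertex rotates that side about its second vertex, which lies on only two sides. So no three sides are concurrent.

Given a finite morphism $\phi\colon Z\to\PP^2$, we write $G_j=\phi^*P_j$, $G=\sum_{j=0}^{10}G_j$ and $U=Z\setminus(D\cup G)$.

\begin{lem}\label{lem: phi}
There are a general tuple $q$ and a morphism $\phi\colon Z\to\PP^2$ with $\phi^*\calO(1)=gH$ such that
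\begin{enumerate}
\item every $G_j$ is smooth and irreducible,
\item every marked point on $D_a$ is an ordinary triple point of $D+G$, with branches $D_a$, $G_a$ and $G_{a+5}$,
\item over each vertex there are $g^2H^2$ ordinary triple points of $G$, none of which lies on $D+B$,
\item every other singular point of $D+B+G$ lying on $G$ is a node, and
\item at each point in {\rm(3)}, the local fundamental group of the complement has abelian image in $\pi_1(U)$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $V_q\subset H^0(Z,gH)^{\oplus3}$ be the space of triples $s$ whose value at every marked point of $D_a$ lies on the line in $\CC^3$ representing $P_a\cap P_{a+5}$, for $1\le a\le4$. By \eqref{eqn: jets}, these conditions are independent. So $V_q$ varies continuously with $q$ as long as $P_a\ne P_{a+5}$. Also by \eqref{eqn: jets}, the evaluation $V_q\to\CC^3$ is surjective at every unmarked point, and the $1$-jet at a marked point is arbitrary subject to the condition on the value.

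It follows that a general $s\in V_q$ has no zero and defines a finite morphism $\phi$. This morphism is \'etale at each marked point of $D_a$, and it sends the tangent direction of $D_a$ there to a general direction. Stratify $Z$ by the curve $D+B$ and its singular points, and stratify $\PP^2$ by $P$ and its singular points. By generic smoothness, away from the marked points, the restriction of $\phi$ to each stratum of $Z$ is transverse to each stratum of $\PP^2$. For general $q$ this proves (1)--(4), since a smooth ample divisor on $Z$ is irreducible.

To obtain (5), we choose $q$ close to a polygon whose sides are tangent to the cubic. Let $p_1\in P_0$ have order $2^{10}-1$, and put $p_j=(-2)^{j-1}p_1$. These ten points are distinct, and $p_{j+1}=-2p_j$ holds cyclically. For $q=p$, the line $P_j$ cuts out $2p_j+p_{j+1}$ on $P_0$. So exactly two sides pass through $p_{j+1}$. The side $P_j$ is transverse to $P_0$ there, and $P_{j+1}$ is simply tangent. Also, $P_a\cap P_{a+5}$ is a point outside $P_0$.

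Choose a general $s_0\in V_p$, with associated morphism $\phi_0$. By the transversality above, every $z\in\phi_0^{-1}(p_{j+1})$ lies outside $D$, and $\phi_0$ is \'etale at $z$. Use the pullbacks $u,v$ of suitably scaled affine equations of $P_j$ and $P_0$ as coordinates at $z$. In the closed unit bidisc, $D+G$ is then given by $uv(v-f(u))=0$, where $|f|<1/2$ and the only zero of $f$ is a double zero at the origin.

Now take a general $q$ close to $p$ and a general $s\in V_q$ close to $s_0$. The coordinates and the function $f$ depend continuously on $(q,s)$, and the points in (3) are the centers of the resulting bidiscs. The function $f$ still has two zeros counted with multiplicity, and the origin is now a simple one. So Lemma \ref{lem: local group} gives (5).
\end{proof}

From now on we fix such a $\phi$. Note that $G\sim13gH$. The following proposition adapts the classical argument that the meridian of a moving curve with normal crossings is central (compare \cite[\S2]{Nor}).

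\begin{prop}\label{prop: central}
For $0\le j\le10$, the meridian of $G_j$ is central in $\pi_1(U)$.
\end{prop}

\begin{proof}
Let $Z'$ be the blow-up of $Z$ at the marked points, and let $G_j'$ be the strict transform of $G_j$. The singular points of the curve $Z'\setminus U$ on $G_j'$ are nodes and the triple points of Lemma \ref{lem: phi}(3). Let $\mathcal N$ be a small regular neighborhood of $G_j'$. Then $\mathcal N\cap U$ is the union of a punctured disc bundle over $G_j'$ minus small discs and of the local complements at these singular points. Each local complement is attached to the bundle along a connected set containing a meridian of $G_j'$. The meridian is central in the fundamental group of the bundle, and each local group has abelian image in $\pi_1(U)$. By van Kampen's theorem, the meridian commutes with the image of $\pi_1(\mathcal N\cap U)$ in $\pi_1(U)$.

It remains to show that this image is the whole group. By \eqref{eqn: jets}, the linear system $|G_j'|$ has no base point on $U$ and defines an immersion of $U$. A general member $G'$ close to $G_j'$ is contained in $\mathcal N$. By Theorem \ref{thm: Lefschetz}(1), the map $\pi_1(G'\cap U)\to\pi_1(U)$ is surjective.
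\end{proof}

\section{Existence Theorems}\label{section: existence}

We attach a surface $Y$ to each admissible pair $(N,n)$. Propositions \ref{prop: simply connected} and \ref{prop: ample} show that it is simply connected and, for large $n$, has ample cotangent bundle. Lemma \ref{lem: small bundle} provides a line bundle on $Y$ that separates many points and is small compared with $K_Y$. We use it in Proposition \ref{prop: filling} to impose singularities on complete intersections in $Y\times S_0$, which leads to Theorem \ref{main: geography}.

The notation of \S\ref{section: preliminary} remains in force. The constants implied by the symbol $O$ never depend on $N$ or $n$.

\subsection{Simply Connected Abelian Covers}\label{subsection: covers}

The curve $D+G$ has four types of points of multiplicity at least $3$:
\begin{itemize}
\item[(I)] the $3k^2-2k$ quadruple points of $D$,
\item[(II)] the $4k$ marked points,
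\item[(III)] the $4k$ triple points of $D$, and
\item[(IV)] the $10g^2H^2$ triple points of $G$.
\end{itemize}
Let $\sigma\colon X\to Z$ be the blow-up of all these points. Denote by $E_{\rm I},\dots,E_{\rm IV}$ the sums of the exceptional curves of each type. Let $\Delta$ be the sum of $E_{\rm III}$, $E_{\rm IV}$ and the strict transform of $D+G$. It is a simple normal crossing divisor.

Let $\Lambda\simeq(\ZZ/N)^{10}$ be the $\ZZ/N$-module with generators $e_0,\dots,e_{10},e'_1,\dots,e'_4$ and relations
\begin{equation}\label{eqn: relations}
e'_a+e_a+e_{a+5}=0\quad(1\le a\le4),\qquad e'_1+e'_2+e'_3+e'_4=0.
\end{equation}
Since $N$ divides $g$ and $k$, we can extract $N$-th roots $\xi_j$ and $\eta_a$ of the equations of $G_j$ and $D_a$. Here $\xi_0$ takes values in $\frac{3g}{N}H$, the other $\xi_j$ in $\frac gNH$, and $\eta_a$ in $\frac kNF_a$. These roots define a $(\ZZ/N)^{15}$-cover of $U$. Its quotient by the kernel of $(\ZZ/N)^{15}\to\Lambda$ is a connected \'etale $\Lambda$-cover of $U$, with monodromy $e_j$ around $G_j$ and $e'_a$ around every component of $D_a$. Let
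\begin{equation*}
\pi\colon Y\longrightarrow X
\end{equation*}
be the normalization of $X$ in this cover, and put $\rho=\sigma\circ\pi$.

\begin{prop}\label{prop: simply connected}
The surface $Y$ is smooth and simply connected. The map $\pi$ is \'etale outside $\Delta$. It has the local form $(u,v)\mapsto(u^N,v)$ over the smooth points of $\Delta$ and $(u,v)\mapsto(u^N,v^N)$ over the nodes.
\end{prop}

\begin{proof}
The meridian of an exceptional curve is a product of meridians of the branches through the corresponding point. By \eqref{eqn: relations}, the monodromy is trivial around the curves of types I and II. Around a curve of type III it is $-e'_b$, where $D_b$ is the curve missing the point. Around a curve of type IV it is $e_0+e_j+e_{j+1}$. So the two monodromies at a node of $\Delta$ form one of the pairs
\begin{equation*}
(e_i,e_j)\ \text{with } i\ne j,\qquad(e_j,e'_a),\qquad(e'_a,-e'_b)\ \text{with } a\ne b,\qquad(e_i,e_0+e_j+e_{j+1}).
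\end{equation*}
Substitute $e'_a=-e_a-e_{a+5}$. Each pair then becomes part of a basis of the free module on $e_0,\dots,e_{10}$, and it involves at most four of these generators. The one remaining relation $\sum_{a=1}^4(e_a+e_{a+5})=0$ involves eight of them. Hence each pair generates a subgroup $(\ZZ/N)^2$ of $\Lambda$. This gives the local forms and the smoothness of $Y$.

The group $\Pi=\pi_1(X\setminus\Delta)$ is the quotient of $\pi_1(U)$ by the meridians of types I and II. Since $Z$ is simply connected, $\Pi$ is normally generated by the meridians of the components of $D+G$. By Proposition \ref{prop: central}, the meridian $\gamma_j$ of $G_j$ is central. Every component of $D_a$ contains a marked point, so its meridian equals $(\gamma_a\gamma_{a+5})^{-1}$ in $\Pi$. Thus $\Pi$ is abelian and generated by $\gamma_0,\dots,\gamma_{10}$. Any point of type I gives the relation $\prod_{a=1}^4\gamma_a\gamma_{a+5}=1$.

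It follows that the monodromy $\Pi/\Pi^N\to\Lambda$ is an isomorphism. So $\pi_1(Y\setminus\pi^{-1}\Delta)$ is generated by the elements $\gamma_j^N$. These are meridians of ramification curves and are null-homotopic in $Y$. Since $\pi_1(Y\setminus\pi^{-1}\Delta)$ surjects onto $\pi_1(Y)$, the surface $Y$ is simply connected.
\end{proof}

\subsection{Ampleness of the Cotangent Bundle}\label{subsection: ampleness}

We compare $\Omega^1_Y$ with the logarithmic cotangent bundle of $(\widehat T,\widehat D)$ through multiplication by $n$. This yields positivity of order $n^2$, while the auxiliary curve $G$ costs only a term of order $n$.

\begin{prop}\label{prop: ample}
There is a constant $n_0$ such that $\Omega^1_Y$ is ample for every admissible pair $(N,n)$ with $n\ge n_0$.
\end{prop}

\begin{proof}
We apply Lemma \ref{lem: criterion} to the curve $R=\rho^{-1}(D\cup B\cup G)$ and the divisor $\rho^*H$. Condition (1) holds because $\sigma$ is a blow-up of points of $D\cup G$ and $\pi$ is finite.

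We first check the hypothesis on $R$. Let $\Gamma$ be a component of $\sigma^{-1}(D\cup B\cup G)$. It is smooth, and $\Gamma\cup\Delta$ has simple normal crossings. We claim that $\Gamma^2<0$. This is clear for the exceptional curves and for the components of $B$. A component of $D$ has square zero on $Z$ and contains a marked point. For $j\ge1$, the curve $G_j$ has square $g^2H^2$ and contains $2g^2H^2$ points of type IV. Finally, $G_0$ has square $9g^2H^2$ and contains $10g^2H^2$ such points. This proves the claim.

Moreover, $\Gamma$ meets the components of $\Delta$ other than itself in at least three points. For a component of $D+B$, use its intersections with $G_0$. For $G_j$, use the curves of type IV. For an exceptional curve, use the branches through its center.

By the local form of $\pi$, the reduced curve $\pi^{-1}(\Gamma)$ is smooth. So its components are disjoint, and they have negative self-intersection by the projection formula. Each of them covers $\Gamma$ with ramification index $N>3$ at all points over at least three points of $\Gamma$. By the Riemann--Hurwitz formula, its genus is at least $2$.

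We now verify condition (2). Let $\widetilde Y$ be the normalization of an irreducible component of $Y\times_Z\widetilde T$ dominating $Y$, and let $\chi\colon\widetilde Y\to Y$ be the finite projection. Consider the composition
\begin{equation*}
\widetilde Y\longrightarrow\widetilde T\longrightarrow T\xrightarrow{\ n\ }T.
\end{equation*}
The ideal of the origin pulls back to an invertible ideal on $\widetilde Y$. Indeed, the origin of $T$ is blown up in $\widetilde T$. At every other $n$-torsion point, $\widetilde T\to Z$ is \'etale and the image point is blown up in $X$. So the composition lifts to a morphism $\mu\colon\widetilde Y\to\widehat T$.

Let $R_0\subset Y$ be the reduced preimage of the union of $E_{\rm II}$ and the strict transform of $D+B$. Since $\pi$ has ramification index $N$ along the strict transform of $D$, we have
\begin{equation}\label{eqn: poles}
R_0\le\rho^*\Big(\frac1ND+G+B\Big).
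\end{equation}
We claim that the pullback of rational forms gives a homomorphism
\begin{equation}\label{eqn: comparison}
\mu^*\Omega^1_{\widehat T}(\log\widehat D)\longrightarrow\chi^*\big(\Omega^1_Y(R_0)\big).
\end{equation}
Both sheaves are locally free and $\widetilde Y$ is normal. So it suffices to check this at a general point of each prime divisor of $\widetilde Y$. There $\chi$ has the form $(t,v)\mapsto(u,v)=(t^e,v)$. A logarithmic form on $\widehat T$ pulls back to a holomorphic combination of $dv$ and $dt/t=du/(eu)$. This proves the claim for the divisors over $R_0$.

Along any other divisor, $\chi$ is generically \'etale, and $\mu$ does not map the divisor into $\widehat D$. Indeed, the divisors over $E_{\rm I}$ and $E_{\rm III}$ map onto $\widehat E$, and the general points of the remaining ones lie over $Z\setminus(D\cup B)$. So the pulled-back forms are holomorphic there, and the claim follows. The map \eqref{eqn: comparison} is an isomorphism over $Y\setminus R$, where both $\chi$ and $\mu$ are \'etale.

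Let $\nu\colon C\to Y$ be nonconstant with $\nu(C)\not\subset R$, and let $Q$ be a quotient line bundle of $\nu^*\Omega^1_Y$. After replacing $C$ by a finite cover, we may assume that $\nu$ lifts to $\widetilde Y$. By \eqref{eqn: comparison}, Lemma \ref{lem: ball} applies to $Q\otimes\nu^*\calO(R_0)$. Since $J\to\PP^1$ has degree $3$, the map $\lambda_a\circ\mu$ has degree $\frac{n^2}{3}F_a\cdot C$ on $C$. Averaging over $a$, we obtain
\begin{equation*}
\deg Q+R_0\cdot C\ge\frac{n^2}{36}F\cdot C.
\end{equation*}
We have $D\sim kF$ and $k/N\le n^2/72$. So \eqref{eqn: poles} and \eqref{eqn: kappa} give
\begin{equation*}
\deg Q\ge\frac{n^2}{72}F\cdot C-(G+B)\cdot C\ge\Big(\frac{n^2}{72\kappa}-91n-\kappa\Big)H\cdot C.
\end{equation*}
The coefficient is positive when $n$ exceeds a constant depending only on $\kappa$.
\end{proof}

\subsection{A Small Line Bundle}\label{subsection: small bundle}

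Sections pulled back from $Z$ do not distinguish the points of a fiber of $\rho$. With such sections alone, singularities could only be imposed along whole orbits of $\Lambda$. The following lemma removes this restriction. Put $E=E_{\rm I}+E_{\rm II}$.

\begin{lem}\label{lem: small bundle}
There are a line bundle $L$ on $Y$ and a set $\Sigma_0\subset\rho^{-1}(U)$ of $\lfloor k/(3N)\rfloor^2$ points such that
\begin{enumerate}
\item $L$ is numerically equivalent to $\pi^*\big((\frac{2k+3g}{N}+g)H-\frac1NE\big)$,
\item $L-H$ is globally generated, and
\item $\calI_\Sigma\otimes L$ is globally generated for every subset $\Sigma\subseteq\Sigma_0$.
\end{enumerate}
\end{lem}

\begin{proof}
A monomial $\prod_j\xi_j^{i_j}\prod_a\eta_a^{i'_a}$ is defined on $\rho^{-1}(U)$ if and only if its exponents satisfy the relations \eqref{eqn: relations} modulo $N$. In that case $\Lambda$ acts on it by the corresponding character.

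Consider the expressions
\begin{equation}\label{eqn: monomials}
s\,\eta_a\prod_{b\ne a}\xi_{j(b)},
\end{equation}
where $a,b\in\{1,2,3,4\}$, $j(b)\in\{b,b+5\}$, and $s$ runs over a basis of $H^0(Z,\frac kN(H-F_a))$. Their $N$-th powers are sections of $(k+3g)H$ on $Z$. We compute the ideal they generate. Outside the four disjoint sets $G_b\cap G_{b+5}$, it is the ideal of $D_1\cap\dots\cap D_4$. Near a point of $G_b\cap G_{b+5}$, it is the ideal of $D_b\cap G_b\cap G_{b+5}$. So it is the ideal of the reduced set of points of types I and II. Therefore the $N$-th powers define a morphism $X\to\PP^r$ that pulls $\calO(1)$ back to $(k+3g)H-E$.

The ratio of any two expressions \eqref{eqn: monomials} is a rational function on $Y$. Since $Y$ is normal, these ratios lift the composition $Y\to X\to\PP^r$ through the finite map $\PP^r\to\PP^r$ that raises the coordinates to the $N$-th power. Let $L_1$ be the pullback of $\calO(1)$ under this lift. It is globally generated, and $NL_1=\pi^*((k+3g)H-E)$.

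The monomials $\xi_0,\xi_5,\xi_{10}$ and $\xi_a\xi_{a+5}^{N-1}$ extend to regular sections on $Y$, again by normality. After multiplication by sections from $Z$, they give sections of $\rho^*(gH)$. Their characters, together with those of the ratios of \eqref{eqn: monomials}, generate the character group of $\Lambda$. Hence any two points in a fiber of $\rho$ over $U$ are separated by $L_1$ or by $\rho^*(gH)$. The sections of $gH$ on $Z$ separate different fibers, as well as tangent vectors over $U$. So with $L_2=L_1+gH$, the sheaf $\calI_o\otimes L_2$ is globally generated for every point $o\in\rho^{-1}(U)$.

Put $L=L_2+\frac kNH$. Then (1) and (2) hold. Let $w=\lfloor k/(3N)\rfloor$. Choose $w^2$ points of $U$ distributed as in Lemma \ref{lem: interpolation}, and let $\Sigma_0$ consist of one preimage of each. Let $\Sigma\subseteq\Sigma_0$ and $z\in Z$. There is a section of $\frac kNH$ vanishing on $\rho(\Sigma)\setminus\{z\}$ but not at $z$. Multiply it by the sections of $\calI_o\otimes L_2$ if $z=\rho(o)$ with $o\in\Sigma$, and by the sections of $L_2$ otherwise. The products generate $\calI_\Sigma\otimes L$ along $\rho^{-1}(z)$. This proves (3).
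\end{proof}

\begin{lem}\label{lem: numbers}
Put $\theta=1-1/N$. On $Y$, we have
\begin{align*}
N^{-10}K_Y^2&=\Big(9-\frac{12}{N^2}\Big)k^2+O(k^{3/2}), & N^{-10}c_2(Y)&=3k^2+O(k^{3/2}),\\
N^{-10}K_Y\cdot L&=\frac{2\theta F\cdot H-12\theta+3}{N}k^2+O(k^{3/2}), & N^{-10}L^2&=\frac{4H^2-3}{N^2}k^2+O(k^{3/2}),\\
N^{-10}K_Y\cdot\rho^*H&=\theta(F\cdot H)k+O(k^{1/2}), & N^{-10}L\cdot\rho^*H&=\frac{2H^2}{N}k+O(k^{1/2}),
\end{align*}
and $N^{-10}(\rho^*H)^2=H^2$. The numbers $F\cdot H$ and $H^2$ on the right are computed on $Z$.
\end{lem}

\begin{proof}
The map $\pi$ has degree $N^{10}$, and $K_Y$ is the pullback of
\begin{equation*}
K_X+\theta\Delta\equiv K_Z+\theta(kF+13gH)-(4\theta-1)E_{\rm I}-(3\theta-1)E_{\rm II}-(2\theta-1)(E_{\rm III}+E_{\rm IV}).
\end{equation*}
We have $g=O(k^{1/2})$. There are $3k^2+O(k)$ points of type I and $O(k)$ points of the other types. The intersection numbers now follow from Lemma \ref{lem: small bundle}(1) and the identity $36\theta^2-3(4\theta-1)^2=9-12/N^2$.

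By additivity of the Euler characteristic,
\begin{equation*}
N^{-10}c_2(Y)=e(X)-\theta\sum_ie(\Delta_i)+\theta^2\,\#\operatorname{Sing}\Delta,
\end{equation*}
where the $\Delta_i$ are the components of $\Delta$. Here $e(X)=3k^2+O(k)$ and $\sum_ie(\Delta_i)=O(k)$. The number of nodes of $\Delta$ is $O(kg+g^2)=O(k^{3/2})$.
\end{proof}

In particular, for fixed $N$ the slope of $Y$ tends to $3-4/N^2$ as $n\to\infty$.

\subsection{Proof of Theorem \ref{main: geography} and its Applications}\label{subsection: proof}

Let $S_0\to S$ be as in Lemma \ref{lem: S0}, and fix a very ample divisor $h$ on $S_0$. From now on, the implied constants may depend on $(S_0,h)$. Let $(N,n)$ be admissible with $n\ge n_0$. On the fourfold $M=Y\times S_0$, consider the classes
\begin{equation*}
A_1=dh+mH,\qquad A_2=8(h+L),
\end{equation*}
where $d$ and $m$ are positive integers. By adjunction, a smooth complete intersection of divisors in these classes has Chern numbers
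\begin{equation}\label{eqn: complete intersection}
\begin{split}
x'&=(K_M+A_1+A_2)^2A_1A_2,\\
y'&=\big(c_2(M)+K_M(A_1+A_2)+A_1^2+A_1A_2+A_2^2\big)A_1A_2.
\end{split}
\end{equation}

The cotangent bundle of $M$ is nef but not ample, because it has trivial quotients along the fibers of the two projections. So we must make sure that our surfaces contain no curve in such a fiber. For an integer $i$, put
\begin{equation*}
v_i=\big(i(i-2)^2,\ i^2(i-2)\big)\in\ZZ^2.
\end{equation*}

\begin{prop}\label{prop: filling}
Suppose that $d,m\ge2$. Let $s_4,s_5,s_6,s_7$ be positive integers whose sum is at most $\lfloor k/(3N)\rfloor^2$. Then there is a smooth projective surface $S'$ with ample cotangent bundle, odd intersection form and
\begin{equation*}
\big(c_1^2(S'),c_2(S')\big)=(x',y')-\sum_{i=4}^7s_iv_i,
\end{equation*}
together with a surjective morphism $S'\to S_0$ inducing an isomorphism of fundamental groups.
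\end{prop}

\begin{proof}
The map $\psi=\rho\times\mathrm{id}\colon M\to Z\times S_0$ has fibers of dimension at most $1$, and it is finite outside the preimage of a surface. So it is semismall. Let $W\subset M$ be the preimage of a general member of the very ample system $|dh+mH|$ on $Z\times S_0$. By Bertini's theorem and Theorem \ref{thm: Lefschetz}(2), $W$ is a smooth connected threefold with $\pi_1(W)\simeq\pi_1(M)\simeq\pi_1(S_0)$. Containing a fiber of either projection of $Z\times S_0$ imposes at least three conditions on a member of $|dh+mH|$. So $W$ contains no fiber of $M\to Y$ or $M\to S_0$. Thus both projections of $W$ are surjective with one-dimensional fibers.

Choose $\sum_is_i$ points of $\Sigma_0$ and one point of $W$ over each. Assign multiplicities $\mu_o$ to these points $o\in W$ so that exactly $s_i$ of them have multiplicity $i$. For every subset $\Sigma$ of these points, the sheaf $\calI_\Sigma\otimes(h+L)$ is globally generated on $M$. To see this, let $\overline\Sigma\subset Y$ be the image of $\Sigma$, and use Lemma \ref{lem: small bundle}(3). Away from $\overline\Sigma\times S_0$, the sections of $(\calI_{\overline\Sigma}\otimes L)\boxtimes h$ suffice. Along the fiber through a point $(o_1,o_2)\in\Sigma$, add the sections of $(\calI_{\overline\Sigma\setminus\{o_1\}}\otimes L)\boxtimes(\calI_{o_2}\otimes h)$.

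Let $\widehat W$ be the blow-up of $W$ at the chosen points, with exceptional planes $E_o$. The class
\begin{equation*}
A=A_2-\sum_o\mu_oE_o=(h+L)+\sum_{j=1}^7\Big(h+L-\sum_{\mu_o\ge j}E_o\Big)
\end{equation*}
is a sum of globally generated classes. Since every $\mu_o$ is at least $4$, we can write $A=(h+L)+4A'+A''$, where $A'=h+L-\sum_oE_o$ and $A''$ are globally generated. Also $L-H$ is globally generated. So a subvariety contracted to a point by $|A|$ is contracted to a point in $Z\times S_0$. The only surfaces contracted to points in $Z\times S_0$ are the $E_o$, and $A$ is ample on them. Hence the morphism defined by $|A|$ is semismall. A general $S'\in|A|$ is therefore a smooth connected surface with $\pi_1(S')\simeq\pi_1(\widehat W)\simeq\pi_1(S_0)$. It surjects onto $S_0$ because $h^2A_1A_2>0$.

By Bertini's theorem, $\Gamma_o=S'\cap E_o$ is a smooth plane curve of degree $\mu_o\ge4$. Its self-intersection on $S'$ is $-\mu_o$. Since $s_5>0$, the intersection form is odd. The surface $S'$ is the resolution of a member of $|A_2|$ on $W$ with ordinary multiple points. A point of multiplicity $i$ lowers $c_1^2$ by $i(i-2)^2$ and $\chi(\calO)$ by $\binom i3$. By Noether's formula, it lowers $(c_1^2,c_2)$ by $v_i$.

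We next show that the $\Gamma_o$ are the only curves on $S'$ contracted by a projection to $Y$ or $S_0$. The irreducible curves $\Gamma\subset\widehat W$ that are contracted by one of these projections and do not lie in any $E_o$ are components of fibers. They form finitely many families of dimension at most $2$. We claim that $h+L$ has positive degree on the members of any such family, except for curves of the form $\Gamma_1\times\{o_2\}$ with $L\cdot\Gamma_1=0$. Indeed, a curve of degree zero maps to a point of $S_0$, and its image in $Y$ has $L$-degree zero. Such a curve $\Gamma_1$ is contracted by $\rho$. There are finitely many of them, and by the choice of $W$ the corresponding curves $\Gamma$ form families of dimension at most $1$. They avoid the $E_o$, so $A\cdot\Gamma=0$. A general $S'$ therefore meets only finitely many of them, and contains those that it meets. We deal with these finitely many curves below, and call them the \textbf{special curves}. The assertion at the start of this paragraph is to be understood apart from them.

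For every other $\Gamma$, the image of $H^0(\widehat W,A)$ in $H^0(\Gamma,A|_\Gamma)$ has dimension at least $3$. If $A'\cdot\Gamma>0$, this follows from the summand $4A'$. If $A'\cdot\Gamma=0$, then $\Gamma$ meets some $E_o$, because $(h+L)\cdot\Gamma>0$. Only finitely many $\Gamma$ meet the $E_o$, and a general member of the base point free system $|A|$ contains none of these, so we may discard them. A dimension count now shows that a general $S'$ contains no curve $\Gamma$ other than the special ones.

A special curve is isomorphic to a curve $\Gamma_1\subset Y$ contracted by $\rho$. By the proof of Proposition \ref{prop: ample}, it is smooth of genus at least $2$. It is contracted by the generically finite map $S'\to S_0$, so it has negative self-intersection. Let $R\subset S'$ be the union of the $\Gamma_o$ and the special curves.

We apply Lemma \ref{lem: criterion} to $R$ and the pullback of $h$. The curves contracted by $S'\to S_0$ lie in $R$ and have negative definite intersection matrix. So condition (1) follows from the Nakai criterion. For condition (2), let $H_Y$ be an ample divisor on $Y$. The map $S'\to Y$ is generically finite and contracts only curves in $R$. By the same argument, there is $c>0$ such that $H_Y\cdot C\ge c\,h\cdot C$ for every curve $C\not\subset R$.

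Now let $\nu\colon C\to S'$ be nonconstant with image not in $R$, and let $Q$ be a quotient line bundle of $\nu^*\Omega^1_{S'}$. The map $S'\to M$ is an immersion outside the $\Gamma_o$. So $Q$ receives a nonzero map from the pullback of $\Omega^1_Y$ or from that of $\Omega^1_{S_0}$. Both bundles are ample, and neither projection is constant on $C$. By the Barton--Kleiman criterion, there is $\delta>0$, independent of $\nu$ and $Q$, such that
\begin{equation*}
\deg Q\ge\delta\min(H_Y\cdot C,\ h\cdot C)\ge\delta\min(c,1)\,h\cdot C.
\end{equation*}
Hence $\Omega^1_{S'}$ is ample.
\end{proof}

It remains to show that the pairs $(x',y')$ are spaced closely enough. We now take $d\ge5$ and $N=d^2$.

\begin{lem}\label{lem: asymptotics}
There are real polynomials $x_d(\tau)$ and $y_d(\tau)$ with the following properties.
\begin{enumerate}
\item If $0\le\tau\le d$ and $m=\lfloor\tau k\rfloor+2$, then
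\begin{equation*}
(x',y')=d^{20}k^2\big(x_d(\tau),y_d(\tau)\big)+O(d^{23}k^{3/2}).
\end{equation*}
\item On $[0,d]$, both polynomials are $O(d^4)$, and $x_d\ge1$.
\item For large $d$, the numbers $y_d(0)$ and $y_d(d)$ are positive, and
\begin{equation*}
\frac{x_d(0)}{y_d(0)}=3+O(1/d),\qquad\frac{x_d(d)}{y_d(d)}=1+O(1/d).
\end{equation*}
\end{enumerate}
\end{lem}

\begin{proof}
Expand \eqref{eqn: complete intersection}, using $K_M=K_Y+K_{S_0}$ and $c_2(M)=c_2(Y)+K_YK_{S_0}+c_2(S_0)$. Each term is a product of three factors. The first is one of the numbers in Lemma \ref{lem: numbers}. The second is $m^j$, where $j\le2$ counts the occurrences of $H$ in the first. The third is a number computed on $S_0$, which is $O(d^2)$. Replace the first factor by its main term and $m$ by $\tau k$, and divide by $N^{10}k^2=d^{20}k^2$. This defines $x_d$ and $y_d$, and it proves (1) and the upper bound in (2).

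The classes $K_Y,K_{S_0},h,H,L$ are nef. So $x'\ge8d\,h^2K_Y^2$, and letting $n\to\infty$ gives $x_d\ge1$.

At $\tau=0$, the terms involving $H$ vanish, and those involving $L$ are $O(d^2/N)=O(1)$. Hence
\begin{equation*}
x_d(0)=72d\,h^2+O(1),\qquad y_d(0)=24d\,h^2+O(1).
\end{equation*}
At $\tau=d$, the class $A_1$ is replaced by $d(h+kH)$. The term $A_1^3A_2$ contributes the same amount to $x_d(d)$ and $y_d(d)$, and this amount is at least $24d^3$. Every other term contains $A_1$ at most twice and contributes $O(d^2)$. This proves (3).
\end{proof}

We can now prove the main theorem.

\begin{proof}[Proof of Theorem \ref{main: geography}]
The vector $v_i$ is a cubic polynomial in $i$, so its fourth difference vanishes. Hence the subgroup generated by $v_4,\dots,v_7$ contains every $v_i$. In particular it contains $v_1=(1,-1)$ and $v_3=(3,9)$. So it is the whole lattice
\begin{equation*}
\mathcal L=\{(x,y)\in\ZZ^2\mid x+y\equiv0\pmod{12}\}.
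\end{equation*}

Let $(x,y)$ be as in the theorem, with $y$ large. Put
\begin{equation*}
d=\lceil y^{1/180}\rceil,\qquad N=d^2,\qquad s=\lfloor y^{5/6}\rfloor,\qquad(x_1,y_1)=(x,y)+s(v_4+v_5+v_6+v_7).
\end{equation*}
Then $x_1/y_1=x/y+O(y^{-1/6})$. So $x_1/y_1$ lies in $(1,3)$, at distance at least $\frac12y^{-1/200}$ from both endpoints. On the other hand, $1/d\le y^{-1/180}$. By Lemma \ref{lem: asymptotics}(3), the function $y_1x_d(\tau)-x_1y_d(\tau)$ changes sign on $[0,d]$. Let $\tau$ be a zero. Since $x_d(\tau)>0$, there is a real number $k_0>0$ such that
\begin{equation*}
(x_1,y_1)=d^{20}k_0^2\big(x_d(\tau),y_d(\tau)\big).
\end{equation*}
By Lemma \ref{lem: asymptotics}(2), there is a constant $c>0$ such that
\begin{equation}\label{eqn: size}
c\,y\,d^{-24}\le k_0^2\le c^{-1}y\,d^{-20}.
\end{equation}

Choose $n\equiv1\pmod{3N}$ with $|n-\sqrt{3k_0+1}|\le3N$. By \eqref{eqn: size}, we have $N=o(k_0^{1/2})$ as $y\to\infty$. So $(N,n)$ is admissible, $n\ge n_0$, and $k=k_0+O(d^2k_0^{1/2})$. Take $m=\lfloor\tau k\rfloor+2$. Lemma \ref{lem: asymptotics} and \eqref{eqn: size} give
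\begin{equation*}
(x',y')-(x_1,y_1)=O(d^{26}k_0^{3/2})=O(d^{11}y^{3/4})=O(y^{146/180}).
\end{equation*}
By Noether's formula, this difference lies in $\mathcal L$. So it equals $\sum_{i=4}^7t_iv_i$ for some integers $t_i=O(y^{146/180})$. Put $s_i=s+t_i$. Then
\begin{equation*}
(x,y)=(x',y')-\sum_{i=4}^7s_iv_i.
\end{equation*}

Since $s$ has order $y^{150/180}$, we have $0<s_i\le2s$ for large $y$. By \eqref{eqn: size}, the number $\lfloor k/(3N)\rfloor^2$ is at least a positive constant times $yd^{-28}$, which has order $y^{152/180}$. So it exceeds $\sum_is_i$ for large $y$. Proposition \ref{prop: filling} now provides the surface $S'$, and the composition $S'\to S_0\to S$ is the required morphism.
\end{proof}

\begin{proof}[Proof of Corollary \ref{main: slopes}]
Let $p/q\in(1,3)$ with $p,q$ positive integers. Apply Theorem \ref{main: geography} to $(x,y)=(12pt,12qt)$ for a large integer $t$. By \eqref{eqn: necessary}, the only other possible slope is $3$. It is attained by compact ball quotients and only by them, and they are not simply connected.
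\end{proof}

\begin{proof}[Proof of Corollary \ref{main: homeomorphism}]
Put $x=5a-b+4$ and $y=a+b+2$. Then $x+y=6(a+1)$ is divisible by $12$. We have $x-y=4a-2b+2$ and $3y-x=4b-2a+2$, and both numbers are at least $2\epsilon a$. So for large $a$, Theorem \ref{main: geography} applies with $S=\PP^2$. It gives a simply connected surface with ample cotangent bundle whose intersection form is odd, with $b^+=a$ and $b^-=b$. Such a form is diagonalizable, and the conclusion follows from Freedman's classification \cite{Fre}.
\end{proof}

\end{document}
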